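\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hn}{\widehat{\nabla}}
\begin{document}
\title{Geodesic rigidity of Riemannian metrics with essential projective symmetries, without completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a connected real-analytic Riemannian manifold of dimension $n\geq 3$, complete or not, has constant curvature if its projective group is essential, and we give a version for smooth metrics. We also prove that the projective maps fixing a point of a smooth Riemannian manifold of dimension $n\geq3$ are simultaneously linearizable, unless the curvature is constant near that point. This local statement fails in every indefinite signature.
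\end{abstract}

\section{Introduction}

Two torsion-free connections on a manifold $M^n$ have the same unparametrized geodesics exactly when
\begin{equation}\label{proj}
\overline{\nabla}=\nabla+\eta\otimes \Id+\Id\otimes\eta
\end{equation}
for a 1-form $\eta$. The connections related to $\nabla$ in this way form its projective class $[\nabla]$. A map or a vector field is \emph{projective} if it preserves this class. A group of projective maps is \emph{essential} if it preserves no connection in $[\nabla]$. Throughout, $\nabla$ is the Levi-Civita connection of a metric $g$, and $W$ is its projective Weyl tensor. For $n\geq3$ and $M$ connected, $W\equiv0$ if and only if $g$ has constant curvature. All objects are $C^\infty$ unless stated otherwise.

The main global result on projective groups is the Riemannian case of the projective Lichnerowicz--Obata conjecture.

\begin{theorem}[Matveev \cite{Mat}]\label{thm:mat}
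A connected Lie group of projective transformations of a complete connected Riemannian manifold of dimension $n\geq2$ preserves the Levi-Civita connection, unless the curvature is constant and positive.
\end{theorem}

Zeghib \cite{Zeg} treated disconnected groups on closed manifolds, and Bolsinov, Matveev and Rosemann \cite{BMR} treated closed Lorentzian manifolds. Completeness cannot simply be dropped from Theorem \ref{thm:mat}. For arbitrary metrics $h_0,h_1$, the field $\sin t\cos t\,\partial_t$ is complete, projective and not affine for $dt^2+\cos^2t\,h_0+\sin^2t\,h_1$, $0<t<\pi/2$. Its flow does, however, preserve another connection in the class.

In conformal geometry, rigidity of essential groups needs no global assumption on the metric.

\begin{theorem}[Ferrand \cite{Fer}, Schoen \cite{Sch}]
If the conformal group of a connected Riemannian manifold of dimension $n\geq3$ preserves no metric in the conformal class, then the manifold is conformally diffeomorphic to the round sphere or to Euclidean space.
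\end{theorem}

There is also a local version: a Riemannian metric is conformally flat near a non-linearizable zero of a conformal vector field \cite{Fra}. See \cite{FM} for other signatures. On the projective side, Nagano and Ochiai \cite{NO} proved flatness near a zero of order two. Ma asked for a local analogue of the Lichnerowicz--Obata conjecture and proved the following, where $D(M,g)$ is the degree of mobility (Definition \ref{def:BM}).

\begin{theorem}[Ma \cite{Ma}]\label{thm:ma}
If a connected Riemannian manifold of dimension $n\geq3$ carries a projective vector field with a non-linearizable zero, then $D(M,g)\geq3$. If $n=3$, the curvature is constant.
\end{theorem}

We prove projective counterparts of both the global and the local conformal theorems. The first result assumes neither compactness nor completeness.

\begin{theorem}\label{thm:global}
Let $(M^n,g)$, $n\geq3$, be a connected Riemannian manifold, and let $F$ be the set of points at which $W$ vanishes to infinite order.
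\begin{enumerate}
\item If $g$ is real-analytic and the group of all its projective transformations is essential, then $g$ has constant curvature.
\item If $g$ is smooth, every connected Lie group acting on $M$ by projective transformations preserves a connection in $[\nabla]$ on $M\setminus F$.
\end{enumerate}
\end{theorem}

In every dimension $n\geq3$ there are smooth metrics of non-constant curvature with an essential projective flow (Remark \ref{rmk:global}). So analyticity is needed in the first part, and $F$ is needed in the second.

Even the case where $W$ has no zeros is not immediate. In conformal geometry the norm of the Weyl tensor then singles out an invariant metric. A projective class offers no such norm, and projective groups of non-flat metrics need not act properly, as $GL_k(\R)$ acting on $\R^k\times N$ shows.

The second result answers the local question in all dimensions $n\geq3$, and for the whole isotropy group at once.

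\begin{theorem}\label{thm:local}
Let $(M^n,g)$, $n\geq3$, be a smooth Riemannian manifold, and let $H$ be the group of all germs of projective maps fixing $o\in M$. Then $g$ has constant curvature near $o$, or else $H$ preserves the germ of a connection in $[\nabla]$ and is linear in some coordinate system at $o$. In particular, $g$ has constant curvature near every non-linearizable zero of a projective vector field.
\end{theorem}

For $n\geq4$ the curvature need not be constant on all of $M$ (Remark \ref{rmk:local}). For three-dimensional Lorentzian metrics, Ma \cite{MaT} proved projective flatness on a cone with vertex at a non-linearizable zero. The next theorem shows that the cone cannot be replaced by a neighbourhood, and that Theorem \ref{thm:local} holds only in definite signature.

\begin{theorem}\label{thm:indef}
For all $p,q\geq1$ there is a smooth metric of signature $(p,q)$ near $0\in\R^{p+q}$ which has a projective vector field with a non-linearizable zero at $0$, and which does not have constant curvature on any neighbourhood of $0$.
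\end{theorem}

For degree of mobility at least three we use the cone construction, which goes back to Solodovnikov, in the form given in \cite{KM,FeM}. The new ingredients there are a minimax argument and an average of connections weighted by curvature. For degree two we study the action on eigenvalues, following \cite{Mat,Zeg,Ma}. The global ordering of eigenvalues is not available on incomplete manifolds, and Lemma \ref{lem:mult} replaces it.

\section{Preliminaries and Backgrounds}

In this section $(M^n,g)$ is a connected Riemannian manifold with $n\geq3$.

\subsection{Projective classes and the bundle of densities}

Let $\hM\to M$ be the bundle of positive densities. A diffeomorphism of $M$ lifts to $\hM$, and we denote the lift by the same letter. The metric defines a function $r>0$ on $\hM$ by $\nu=r^{n+1}\mathrm{vol}_g$, so that $\hM=\R_+\times M$. The dilations $r\mapsto cr$ and their generator $\xi=r\partial_r$ do not depend on $g$.

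For $x\in M$, let $A_x$ be the affine space of covectors $\theta$ on $\hM$ over $x$ with $\theta(\xi)=1$, taken modulo dilations. A connection on $M$ induces a principal connection on $\hM$, that is, a section $\theta$ of $A$. The Levi-Civita connection gives $dr/r$, and the change \eqref{proj} replaces $\theta$ by $\theta-\eta$. So \emph{the connections in $[\nabla]$ correspond naturally to the sections of $A$}.

A nowhere vanishing function $\rho$ on $\hM$, homogeneous of degree $2$ in $r$, defines such a section:
$$\theta_\rho=\frac{d\rho}{2\rho}.$$
It is preserved by every map that multiplies $\rho$ by a constant.

\begin{lemma}\label{lem:lin}
Let $H$ be a group of germs of projective maps fixing $o$. If $H$ fixes a point of $A_o$, then $H$ is linear in some coordinate system at $o$ and preserves the germ of a connection in $[\nabla]$.
\end{lemma}

\begin{proof}
We follow \cite[Proposition 2.1]{Ma}. The points of $A_o$ correspond to the $GL_n$-orbits in the fibre over $o$ of the projective Cartan bundle \cite{KNa}. Take a frame $p$ in the fixed orbit. Each $h\in H$ lifts to an automorphism with $h(p)=pa$ for some $a\in GL_n$. Hence
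$$h(\exp_pv)=\exp_{pa}v=\exp_p(av)\,a$$
for small $v\in\mathfrak g_{-1}=\R^n$. So $h$ is the linear map $a$ in the projective normal coordinates defined by $p$. It also preserves the $GL_n$-reduction through the image of $\exp_p|_{\R^n}$, which is a connection in $[\nabla]$.
\end{proof}

\subsection{BM-structures and degree of mobility}

\begin{definition}\label{def:BM}
A \emph{BM-structure} is a self-adjoint $(1,1)$-tensor $L$ with
\begin{equation}\label{BM}
(\nabla_XL)Y=g(X,Y)\Lambda+g(\Lambda,Y)X,\qquad \Lambda=\tfrac12\operatorname{grad}\tr L .
\end{equation}
The \emph{degree of mobility} $D(M,g)$ is the dimension of the space of BM-structures.
\end{definition}

We use four known facts.

\medskip\noindent
\textbf{(F1)} \cite{EM} The space $\cS$ of weighted tensors $\sigma=r^{-2}Lg^{-1}$, with $L$ a BM-structure, depends only on $[\nabla]$. So projective maps act linearly on it. We call its elements \emph{solutions}. They correspond to the parallel sections of a linear connection on a bundle of rank $(n+1)(n+2)/2$. In particular they are determined by their germ at a point, and they are analytic if $g$ is. The function $\det\sigma:=r^2\det L$ on $\hM$ does not depend on $g$. Positive definite solutions correspond to the Riemannian metrics with the same geodesics as $g$, by
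\begin{equation}\label{gsigma}
g_\sigma=(\det L)^{-1}g(L^{-1}\cdot,\cdot).
\end{equation}
The Levi-Civita connection of $g_\sigma$ corresponds to $\theta_{\det\sigma}$.

\medskip\noindent
\textbf{(F2)} \cite{MT} Write the adjugate of $L+s\,\Id$ as $\sum_js^jI_j$. Each $I_j$ is a Killing tensor: $g(I_j\dot\gamma,\dot\gamma)$ is constant along every geodesic $\gamma$.

\medskip\noindent
\textbf{(F3)} (Levi-Civita; see the splitting lemma of \cite{BM}.) Suppose that $\lambda$ is a simple eigenvalue of $L$ near a point. Put $\chi=\prod|\lambda_i-\lambda|$, the product running over the other $n-1$ eigenvalues. There are local coordinates $(s,y)$ in which $\partial_s$ spans the eigenline, $\lambda=\lambda(s)$, and $g$ is the sum of $\chi\,ds^2$ and terms in $dy$ alone. If the other eigenvalues are identically $0$ or $1$, and $0<\lambda<1$, then locally
\begin{equation}\label{warp}
g=dt^2+\lambda(t)\,h_0+(1-\lambda(t))\,h_1 .
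\end{equation}
Here $h_0$ and $h_1$ are metrics in separate groups of variables, corresponding to the eigenvalues $0$ and $1$.

\medskip\noindent
\textbf{(F4)} (Kiosak and Matveev \cite{KM}; see also \cite[Section 2.2]{FeM}, where $B$ has the opposite sign.) If $D(M,g)\geq3$, there is a constant $B$ such that every BM-structure satisfies
\begin{equation}\label{ext}
\nabla\Lambda=m\,\Id-BL,\qquad dm=-2B\,g(\Lambda,\cdot)
\end{equation}
for some function $m$ depending on $L$.

\subsection{Metrics of cone type}

\begin{definition}
The metric $g$ is of \emph{cone type} if $D(M,g)\geq2$ and the conclusion of (F4) holds.
\end{definition}

The constant $B$ is then unique. Indeed, two different constants would force every $L$ to be pointwise a multiple of $\Id$, and then a constant multiple by \eqref{BM}.

Let $g$ be of cone type. Define a torsion-free connection on $\hM=\R_+\times M$ by
\begin{equation}\label{cone}
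\hn\xi=\Id,\qquad \hn_XY=\nabla_XY-Bg(X,Y)\,\xi
\end{equation}
for vector fields $X,Y$ on $M$. Equations \eqref{BM} and \eqref{ext} say exactly that
$$\hat\sigma=r^{-2}\big(Lg^{-1}-\xi\otimes\Lambda-\Lambda\otimes\xi+m\,\xi\otimes\xi\big)$$
is parallel. So every solution $\sigma$ is the projection of a unique parallel symmetric 2-vector $\hat\sigma$. The projective invariance of $\hn$ is known (compare \cite{GM}), and we include a short proof.

\begin{lemma}\label{lem:inv}
Let $\sigma$ be positive definite on a connected open set, and let $\bar r$ be the radial function of $g_\sigma$. Over that set, $\hn$ is given by \eqref{cone} for the metric $g_\sigma$ and some constant $B(\sigma)$. Moreover,
\begin{equation}\label{sigmahat}
\hat\sigma=\bar r^{-2}\big(g_\sigma^{-1}+B(\sigma)\,\xi\otimes\xi\big)
\end{equation}
in the splitting defined by $\bar r$. Every projective map or germ that preserves $\cS$ is affine for $\hn$.
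\end{lemma}

\begin{proof}
Put $\eta=-d\log(\bar r/r)$. The lift of $X$ tangent to the level sets of $\bar r$ is $X+\eta(X)\xi$. For these lifts, \eqref{cone} becomes
$$\hn_XY=\overline\nabla_XY-Q(X,Y)\,\xi .$$
Here $Q$ is symmetric and $\overline\nabla$, given by \eqref{proj}, is the Levi-Civita connection of $g_\sigma$. Write
$$\hat\sigma=\bar r^{-2}(g_\sigma^{-1}+\xi\otimes V+V\otimes\xi+\bar m\,\xi\otimes\xi).$$
The three components of $\hn\hat\sigma=0$ give $V=0$, $Q=\bar m\,g_\sigma$ and $d\bar m=0$. This proves the first two claims, with $B(\sigma)=\bar m$.

Now let $\varphi$ be projective and preserve $\cS$. Both $\hn$ and $\varphi^*\hn$ have the form \eqref{cone} for the metric $\varphi^*g$, and all solutions have parallel lifts for both. They agree by the uniqueness of the constant.
\end{proof}

The next two lemmas produce invariant points of $A_x$, according to the sign of $B$.

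\begin{lemma}\label{lem:neg}
Let $C\subset\cS$ be a nonempty convex cone of solutions that are positive definite at $x$, and suppose $B(\sigma)\leq0$ for all $\sigma\in C$. Then $C$ determines a point $\theta_C(x)\in A_x$, naturally with respect to projective maps preserving $\cS$. If the elements of $C$ are positive definite everywhere, then $\theta_C$ is a smooth section of $A$.
\end{lemma}

\begin{proof}
Fix a point of $\hM$ over $x$, and put $q_\sigma(f)=\hat\sigma(f,f)$ for covectors $f$ at that point. By \eqref{sigmahat}, the restriction of $q_\sigma$ to $A_x$ is a proper convex quadratic function, and its minimum has the sign of $B(\sigma)$.

Given $\sigma_1,\dots,\sigma_k\in C$, let $f_0\in A_x$ minimize $\max_iq_{\sigma_i}$. Consider the functions $q_{\sigma_i}$ that attain the maximum at $f_0$. Some convex combination of them has zero gradient at $f_0$. This combination is $q_\sigma$ for some $\sigma\in C$, so
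$$\max_iq_{\sigma_i}(f_0)=q_\sigma(f_0)=\min_{A_x}q_\sigma\leq0 .$$
Hence the compact convex sets $A_x\cap\{q_\sigma\leq0\}$ have the finite intersection property, and they have a common point. Therefore
$$K=\{f:\ f(\xi)\geq0,\ q_\sigma(f)\leq0\text{ for all }\sigma\in C\}$$
is a nonzero closed convex cone. We have $f(\xi)>0$ on $K\setminus\{0\}$, because $\sigma$ is positive definite at $x$.

Using the Koszul--Vinberg integral \cite{Vin}, put
$$\theta_C(x)=\frac{\int_Kf\,e^{-f(\xi)}\,df}{\int_Kf(\xi)\,e^{-f(\xi)}\,df},$$
where $df$ is any Lebesgue measure on the span of $K$. This covector takes the value $1$ on $\xi$. It is natural under dilations and, by Lemma \ref{lem:inv}, under projective maps.

Suppose finally that the elements of $C$ are positive definite everywhere. Parallel transport preserves each $q_\sigma$, and $f(\xi)$ cannot vanish along the transport of a nonzero $f\in K$. So the cones $K$ are parallel. In a local frame obtained by parallel transport along rays, $K$ is constant and $\xi$ varies smoothly. Hence $\theta_C$ is smooth.
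\end{proof}

If $B>0$, rescale $g$ so that $B=1$. Then $\hn$ is the Levi-Civita connection of the Riemannian metric $\hat g=dr^2+r^2g$. Its curvature $\hat R$ is the lift of
$$R(X,Y)Z-g(Y,Z)X+g(X,Z)Y,$$
and $W$ is the trace-free part of this tensor.

By de Rham's theorem \cite[Chapter IV, \S5]{KN}, there is locally a parallel orthogonal splitting
$$T\hM=E_0\oplus E_1\oplus\dots\oplus E_l,$$
tangent to a local Riemannian product. The restricted holonomy group is trivial on $E_0$. It is a product of nontrivial groups, each acting irreducibly on one $E_i$, $i\geq1$, and trivially on the others. Let $\xi_i$ and $\hat R_i$ be the components of $\xi$ and $\hat R$ in $E_i$. For $i\geq1$ and $j\geq0$ put
$$\rho_i=|\xi_i|^2,\qquad w_{ij}=\rho_i^{\,j+2}\,|\hn^j\hat R_i|^2 .$$

\begin{lemma}\label{lem:pos}
\begin{enumerate}
\item $\hat R_i$ vanishes on a neighbourhood of the zero set of $\rho_i$.
\item An affine map that carries the restricted holonomy group at a point to the one at its image permutes $E_1,\dots,E_l$. It permutes the forms $\theta_{\rho_i}$ and the functions $w_{ij}$ accordingly. Dilations preserve each of these objects.
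\end{enumerate}
\end{lemma}

\begin{proof}
Since $\hn\xi=\Id$, the field $\xi_i$ comes from a field on the $i$-th factor whose covariant derivative is the identity. In normal coordinates at one of its zeros, this field is the Euler field. The Lie derivative of the metric along it is twice the metric. So the coefficients of the metric are homogeneous of degree zero, hence constant. This proves the first claim.

The $E_i$, $i\geq1$, are pairwise inequivalent representations, so they are the only nontrivial irreducible subspaces. Each carries a unique invariant inner product up to scale. So the map permutes them and multiplies their metrics by constants. It also preserves $\xi$ whenever it comes from $M$ or is a dilation, which are the only cases we use. Multiplying the metric on $E_i$ by $c$ multiplies $\rho_i$ by $c$ and $|\hn^j\hat R_i|^2$ by $c^{-j-2}$. So $\theta_{\rho_i}$ and $w_{ij}$ are unchanged. Dilations form a connected group, so they induce the trivial permutation.
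\end{proof}

\section{Local results}

\subsection{The Riemannian case, proof of Theorem \ref{thm:local}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By (F1) we may shrink $M$ to a ball on which every germ of a solution at $o$ is defined. Then $H$ acts on $\cS$ and preserves the open convex cone $C$ of solutions that are positive definite at $o$. By Lemma \ref{lem:lin}, it is enough to find a fixed point of $H$ in $A_o$, or to show that the curvature is constant near $o$. If $\dim\cS=1$, then $H$ acts by homotheties and we are done.

\emph{Case 1: $\dim\cS\geq3$.} By (F4), $g$ is of cone type. If $B(\sigma)\leq0$ for all $\sigma\in C$, then $H$ fixes $\theta_C(o)$ by Lemma \ref{lem:neg}.

Otherwise we replace $g$ near $o$ by a projectively equivalent metric with $B=1$. This does not change $W$. Shrink the ball until the restricted holonomy group of $\hM$ stops decreasing. Every $h\in H$ is affine for $\hn$, so Lemma \ref{lem:pos} applies to it. If $l=0$, then $\hat R=0$ and the curvature is constant near $o$. If $l\geq1$, no $\hat R_i$ with $i\geq1$ vanishes over a whole neighbourhood of $o$, by the choice of the ball. So $\rho_1,\dots,\rho_l$ are positive over $o$, and $H$ fixes $\frac1l\sum_i\theta_{\rho_i}(o)$.

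\emph{Case 2: $\dim\cS=2$ and no nonzero solution vanishes at $o$.} The closure of $C$ contains no line, so it is a sector. Its two edges, spanned by solutions $\sigma_0$ and $\sigma_1$, are permuted by $H$. Write
$$\det(a\sigma_0+b\sigma_1)=\sum_kc_k\,a^kb^{n-k}.$$
Each element of $H$ takes $c_k$ to a constant multiple of $c_k$ or of $c_{n-k}$. Some $c_k$ is nonzero over $o$, and the average of $\theta_{c_k}(o)$ over all such $k$ is fixed by $H$.

\emph{Case 3: $\dim\cS=2$ and some BM-structure $L\not\equiv0$ vanishes at $o$.} Let $g_\beta$ be the metric corresponding to $\Id+\beta L$, for $\beta\in\R$. It equals $g$ at $o$, and its Levi-Civita connection is given by \eqref{proj} with
$$\eta=-\tfrac12\,d\log\det(\Id+\beta L).$$
The line of solutions vanishing at $o$ is $H$-invariant. So for each $h\in H$ there are constants $a>0$, $c\neq0$, $c'$ with
$$h^*g_\beta=a\,g_{c\beta+c'}\quad\text{for all }\beta .$$
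If $\Lambda(o)=0$, then $\eta(o)=0$ for all $\beta$, and $H$ fixes the value of $dr/r$ at $o$.

Suppose $\Lambda(o)\neq0$. The Ricci tensor of $g_\beta$ is $\mathrm{Ric}_g-(n-1)(\nabla\eta-\eta\otimes\eta)$. At $o$ we have $|\eta|^2=\beta^2|\Lambda|^2$ and
$$\operatorname{div}\eta=-\tfrac12\beta\,\Delta\tr L+\tfrac12\beta^2|\nabla L|^2,\qquad |\nabla L|^2=2(n+1)|\Lambda|^2,$$
the last identity coming from \eqref{BM}. So the scalar curvature of $g_\beta$ at $o$ has the form
$$S(\beta)=S_0+S_1\beta-n(n-1)|\Lambda(o)|^2\beta^2 .$$
Since $S(\beta)=a^{-1}S(c\beta+c')$, the unique critical point $\beta_0$ of $S$ satisfies $c\beta_0+c'=\beta_0$. Hence $H$ acts by homotheties of $g_{\beta_0}$, and it preserves the Levi-Civita connection of that metric.

Finally, the flow of a projective vector field vanishing at $o$ defines a subgroup of $H$. This gives the last assertion.
\end{proof}

\begin{remark}\label{rmk:local}
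Let $n\geq4$, and use coordinates $(x,\varrho,\vartheta)$ on $\R\times\R^{n-1}$, where $(\varrho,\vartheta)$ are polar coordinates. Let $h$ be a metric of non-constant curvature on $S^{n-2}$ that is round outside a small closed ball $K$. Remove the set $\{\varrho=1,\ \vartheta\in K\}$. Take the flat metric for $\varrho\leq1$, and $dx^2+d\varrho^2+\varrho^2h$ for $\varrho\geq1$. This is a smooth metric of non-constant curvature on a connected manifold. Since $dx$ is parallel and $V=x\partial_x+\varrho\partial_\varrho$ satisfies $\nabla V=\Id$, the field $xV$ is projective. It vanishes to order two at the origin. So the global conclusion of Theorem \ref{thm:ma} does not extend to $n\geq4$.
\end{remark}

\subsection{The indefinite case, proof of Theorem \ref{thm:indef}}

We start from a metric in Levi-Civita's normal form, whose two-dimensional part belongs to the families in \cite{Mat2}. We then find coordinates in which it differs from a flat metric by exponentially small terms.

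\begin{proof}[Proof of Theorem \ref{thm:indef}]
Let $n=p+q$, and let $\langle\cdot,\cdot\rangle$ have signature $(p-1,q-1)$ on $\R^{n-2}$. Put $f(z)=z^{-3}e^{1/z}$. For $\lambda_1>\lambda_2>0$ and $\zeta\in\R^{n-2}$, define
\begin{align*}
g&=(\lambda_1-\lambda_2)\big(f(\lambda_1)\,d\lambda_1^2-f(\lambda_2)\,d\lambda_2^2\big)+\lambda_1\lambda_2\,\langle d\zeta,d\zeta\rangle,\\
X&=\lambda_1^2\,\partial_{\lambda_1}+\lambda_2^2\,\partial_{\lambda_2}-\tfrac12\,\zeta\cdot\partial_\zeta .
\end{align*}
By Levi-Civita's theorem (see \cite{BM}), $L=\mathrm{diag}(\lambda_1,\lambda_2,0,\dots,0)$ satisfies \eqref{BM}. Since $z^2f'/f=-3z-1$, we get
$$g^{-1}\mathcal L_Xg=L+(\tr L-1)\,\Id .$$
Thus $g^{-1}\mathcal L_Xg-\frac1{n+1}\tr(g^{-1}\mathcal L_Xg)\,\Id=L-\frac{1}{n+1}\Id$ satisfies \eqref{BM}. This is the condition for $X$ to be projective \cite[Section 2.1]{Mat}.

Write $\lambda_{1,2}=u\pm\sqrt\delta$ and $f(u\pm\sqrt\delta)=P\pm\sqrt\delta\,Q$. The functions $P,Q$ are analytic in $(u,\delta)$ for $u>0$ and $|\delta|<u^2$, and
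\begin{align*}
g&=4P\,du\,d\delta+4\delta Q\,du^2+Q\,d\delta^2+(u^2-\delta)\langle d\zeta,d\zeta\rangle,\\
X&=(u^2+\delta)\,\partial_u+4u\delta\,\partial_\delta-\tfrac12\,\zeta\cdot\partial_\zeta .
\end{align*}
By analyticity, $X$ remains projective for $\delta\leq0$. Now introduce coordinates $(u,v,Z)$ by
$$\zeta=\frac Zu,\qquad \delta=\frac{w}{2f(u)},\qquad w=v+\frac{\langle Z,Z\rangle}{2u}.$$
We work on $N=\{0<u<\varepsilon,\ |v|<1,\ |Z|<1\}$, with $\varepsilon$ small and $|Z|$ the Euclidean norm.

Call a function on $N$ \emph{moderate} if it and each of its partial derivatives is bounded by some power of $1/u$. Call it \emph{negligible} if it is $e^{-1/u}$ times a moderate function. A negligible function extends smoothly by zero to $u\leq0$. The function $\delta$ and the coefficients of $d\delta$ are negligible. The function $f(u)\delta$ and the coefficients of $f(u)\,d\delta$ are moderate.

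The quotient
$$\frac{f(u+u^2z)}{f(u)}=(1+uz)^{-3}e^{-z/(1+uz)}$$
is analytic near $(u,z)=(0,0)$. So $P/f(u)$ and $u^2Q/f(u)$ are analytic functions of $(u,\delta/u^4)$ near $(0,0)$. It follows that $(P-f(u))/f(u)$ and $(Q-f'(u))/f(u)$ are negligible. Modulo negligible terms we therefore have
\begin{align*}
g&\equiv4f(u)\,du\,d\delta+4\delta f'(u)\,du^2+u^2\langle d\zeta,d\zeta\rangle\\
&=2\,du\,dw+u^2\langle d\zeta,d\zeta\rangle=2\,du\,dv+\langle dZ,dZ\rangle .
\end{align*}
Likewise $Xu\equiv u^2$, $Xw\equiv(u-1)w$ and $XZ\equiv(u-\frac12)Z$. So
$$X\equiv u\,(u\partial_u+v\partial_v+Z\cdot\partial_Z)-v\partial_v-\tfrac12Z\cdot\partial_Z .$$
This last field is projective for the flat metric $2\,du\,dv+\langle dZ,dZ\rangle$. We extend $g$ and $X$ to $u\leq0$ by these flat expressions. The result is a smooth metric of signature $(p,q)$ near $0$, with a smooth projective vector field.

For small $u\neq0$ we have $Xu>0$, so $0$ is an isolated zero of $X$. The linear part of $X$ at $0$ is singular. A singular linear field has no isolated zero, so $X$ is not linearizable.

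The surface $Z=0$, $u>0$ is totally geodesic. With $G=1/f$, its Gauss curvature where $\delta>0$ is
$$\frac{G(\lambda_1)-G(\lambda_2)}{2(\lambda_1-\lambda_2)^3}-\frac{G'(\lambda_1)+G'(\lambda_2)}{4(\lambda_1-\lambda_2)^2}.$$
So at the point $(u,0,0)$ it equals $-G'''(u)/24$. Since $G(u)=u^3e^{-1/u}$, this is not constant on any interval $(0,\varepsilon')$.
\end{proof}

\section{Global results without completeness}

In this section $(M^n,g)$ is a connected Riemannian manifold with $n\geq3$, and $G$ is a group acting on it by projective transformations. Let $C\subset\cS$ be the convex cone of solutions that are positive definite at every point. It is nonempty and $G$-invariant.

\subsection{The case of cone type}

\begin{proposition}\label{prop:cone}
If $g$ is of cone type, then $G$ preserves a connection in $[\nabla]$ on $M\setminus F$.
\end{proposition}

\begin{proof}
If $B(\sigma)\leq0$ for all $\sigma\in C$, take the section $\theta_C$ of Lemma \ref{lem:neg}. Otherwise we may replace $g$ by a projectively equivalent metric with $B=1$. Then $G$ acts affinely on the Riemannian manifold $\hM$, by Lemma \ref{lem:inv}.

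The functions $w_{ij}$ descend locally to $M$, where they are defined up to a permutation of the index $i$. Using an exhaustion of $M$ by compact sets, choose constants $\varepsilon_j>0$ so that the series
$$w_i=\sum_j\varepsilon_jw_{ij}$$
converge locally uniformly with all derivatives. By Lemma \ref{lem:pos}, $w_i$ vanishes near the zero set of $\rho_i$, so $w_i\theta_{\rho_i}$ extends smoothly by zero.

If $x\notin F$, then some $\hat R_i$ does not vanish to infinite order over $x$. By the same lemma $\rho_i>0$ there, so $w_i(x)>0$. Hence
$$\theta=\frac{\sum_{i=1}^lw_i\,\theta_{\rho_i}}{\sum_{i=1}^lw_i}$$
is a smooth section of $A$ over $M\setminus F$. It does not depend on the numbering of the factors, so it is globally defined and $G$-invariant.
\end{proof}

\subsection{The case $D(M,g)=2$}

\begin{proposition}\label{prop:two}
Suppose $D(M,g)=2$, and suppose that $g$ is analytic or that $G$ is a connected Lie group. Then $G$ preserves a connection in $[\nabla]$ on all of $M$, or $g$ is projectively equivalent to a Riemannian metric of cone type.
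\end{proposition}

We begin with some reductions. If $C$ is a ray, then $G$ acts by homotheties. Otherwise the closure of $C$ is a sector whose edges are spanned by positive semidefinite solutions $\sigma_0$ and $\sigma_1$. A subgroup of index at most two preserves both edges. If this subgroup preserves a connection, then $G$ preserves the average of its translates. So we may assume that
$$\varphi^*\sigma_i=\alpha_i(\varphi)\,\sigma_i\qquad(\varphi\in G,\ i=0,1),$$
with $\alpha_i>0$. We may also assume that $\alpha_0\neq\alpha_1$ for some $\varphi$, since otherwise $G$ again acts by homotheties.

Replace $g$ by the metric of $\sigma_0+\sigma_1$. Then $\sigma_1$ corresponds to a BM-structure $L$ with $0\leq L\leq\Id$, and $\sigma_0$ corresponds to $\Id-L$. Put $\ell(z)=\alpha_0(1-z)+\alpha_1z$. By \eqref{gsigma}, for $\varphi\in G$ we have
$$\varphi^*g=(\det\ell(L))^{-1}g(\ell(L)^{-1}\cdot,\cdot),\qquad \varphi^*L=\alpha_1L\,\ell(L)^{-1}.$$

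Where $\lambda$ is a simple eigenvalue with $0<\lambda<1$, define, in the notation of (F3),
$$\mu=\frac{\lambda}{1-\lambda},\qquad \Phi=\frac{\chi\,|d\lambda|^2}{(1-\lambda)^{n+1}}=\frac{\lambda'(s)^2}{(1-\lambda)^{n+1}} .$$
Let $\Pi$ be the product of the $\ell(\lambda_i)$ over the other eigenvalues. The formulas above give
$$|d\lambda|^2\circ\varphi=\frac{(\alpha_0\alpha_1)^2\,\Pi}{\ell(\lambda)^2}\,|d\lambda|^2,\qquad
\chi\circ\varphi=\frac{(\alpha_0\alpha_1)^{n-1}}{\ell(\lambda)^{n-1}\,\Pi}\,\chi,\qquad
1-\lambda\circ\varphi=\frac{\alpha_0(1-\lambda)}{\ell(\lambda)}.$$
Therefore
\begin{equation}\label{semi}
\mu\circ\varphi=\frac{\alpha_1}{\alpha_0}\,\mu,\qquad \Phi\circ\varphi=\alpha_1^{n+1}\,\Phi .
\end{equation}

If $G$ is connected, some generator $X$ of its action satisfies $X\mu=\mu$ and $X\Phi=\gamma\Phi$, with a single constant $\gamma$. In particular $d\lambda\neq0$ wherever $\mu$ is defined. Both $\mu$ and $\Phi$ are locally functions of $s$, so
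\begin{equation}\label{power}
\Phi=c\,\mu^\gamma ,
\end{equation}
where $c>0$ is locally constant.

Let $m_0(x)$ and $m_1(x)$ be the multiplicities of $0$ and $1$ as eigenvalues of $L$ at $x$.

\begin{lemma}\label{lem:mult}
Under these assumptions, the following statements hold for $m_0$, and by symmetry for $m_1$.
\begin{enumerate}
\item If $m_0(x)\geq k+1$, then $m_0\geq k$ near $x$.
\item If $m_0\geq k$ on a nonempty open set, then $m_0\geq k$ on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Killing tensors of (F2). For $k\geq2$, we have $m_0\geq k$ at a point if and only if $I_0,\dots,I_{k-2}$ vanish there. Also, since $L\geq0$, the tensor $I_j$ is positive definite at any point where $m_0=j<n$.

(1) The tensors $I_0,\dots,I_{k-1}$ vanish at $x$. Join a nearby point $y$ to $x$ by a geodesic. Its velocity at $y$ is null for all these tensors, so $m_0(y)\geq k$.

(2) This is clear if $g$ is analytic. For $k\geq2$ it holds because a Killing tensor that vanishes on an open set vanishes identically. There remains the case $k=1$ with $G$ connected.

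Suppose that $z$ is a boundary point of the interior of $\{\det L=0\}$. By (1), $m_0(z)=1$. So the smallest eigenvalue $\lambda$ is simple and less than $1$ near $z$. By (F3) it is a function $\lambda(s)\geq0$, with $s(z)=0$. This function vanishes to infinite order at $0$, but it is positive at points arbitrarily close to $0$, say on the right.

Since $\lambda'\neq0$ wherever $\lambda>0$, the function $\lambda$ is positive and increasing on an interval $(0,\varepsilon)$. There \eqref{power} reads
$$\lambda'^2=c\,\lambda^\gamma(1-\lambda)^{n+1-\gamma}.$$
If $\gamma\geq2$, then $\lambda$ cannot reach $0$ at a finite value of $s$. If $\gamma<2$, then $\lambda$ is asymptotic to a positive multiple of $s^{2/(2-\gamma)}$, so it does not vanish to infinite order. Both cases are impossible. So there is no such $z$, and $\det L\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
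We first look for an invariant connection among the coefficients of a determinant. If none of them works, $L$ has a single non-constant eigenvalue. We then determine that eigenvalue from its behaviour near a zero.

\emph{Step 1: reduction to one non-constant eigenvalue.} Write
$$\det(a\sigma_0+b\sigma_1)=r^2\prod_i\big(a(1-\lambda_i)+b\lambda_i\big)=\sum_kc_k\,a^kb^{n-k}.$$
Every element of $G$ multiplies $c_k$ by a constant. Moreover, $c_k>0$ over $x$ if and only if $m_0(x)\leq k\leq n-m_1(x)$. So if $\max m_0+\max m_1\leq n$, some $c_k$ is positive everywhere and $G$ preserves $\theta_{c_k}$.

Assume from now on that $\max m_0+\max m_1\geq n+1$, and put $k_i=\max m_i-1\geq0$. By Lemma \ref{lem:mult}, $m_i\geq k_i$ everywhere. At a point where $m_0=k_0+1$ we get $k_0+1+k_1\leq n$. Hence $k_0+k_1=n-1$.

So $L$ has $k_0$ eigenvalues identically $0$ and $k_1$ eigenvalues identically $1$. The remaining eigenvalue $\lambda=\tr L-k_1$ is smooth and takes both values $0$ and $1$. By Lemma \ref{lem:mult} again, $M^\circ=\{0<\lambda<1\}$ is dense. After exchanging $\sigma_0$ and $\sigma_1$ if necessary, we may assume $k_0\geq1$.

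On $M^\circ$ the metric has the local form \eqref{warp}. Define
$$b=\frac{|d\lambda|^2}{4\lambda(1-\lambda)}=\frac{\Phi}{4\mu^{k_0+1}} .$$
By \eqref{semi}, each element of $G$ multiplies $b$ by a constant.

\emph{Step 2: behaviour at a zero of $\lambda$.} Put $f=\sqrt\lambda$, regarded locally as a function of $t$. By \eqref{warp},
\begin{equation}\label{jac}
f'^2=b\,(1-\lambda),\qquad f''=-\kappa f,
\end{equation}
where $\kappa$ is the sectional curvature of a plane spanned by $\partial_t$ and a vector in $\ker L$.

Choose a geodesic segment $\Gamma:[0,1]\to M$ with $\lambda(\Gamma(0))=0$ and $\Gamma((0,1])\subset M^\circ$. Continue the coordinate $t$ along $\Gamma$. Since $|dt|=1$, it has a finite limit $t_0$ at $\Gamma(0)$.

Suppose that $f$ is a single-valued function of $t$ along $\Gamma$, as it will be in Steps 3 and 4. Then \eqref{jac} holds on a one-sided neighbourhood of $t_0$. There $\kappa$ is bounded, and $f\to0$ as $t\to t_0$. So $f'$ has a finite limit at $t_0$. This limit is nonzero, since otherwise Gronwall's inequality would give $f\equiv0$. Thus, near $t_0$, \emph{$b$ is a function of $\mu$ with a finite positive limit as $\mu\to0$}. The same holds for every translate of $\Gamma$ by $G$.

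\emph{Step 3: $b$ is locally constant if $G$ is connected.} By \eqref{power}, on each component of $M^\circ$ the function $b$ is a positive multiple of $\mu^{\gamma-k_0-1}$. In particular $t$ is a strictly monotone function of $\lambda$ along $\Gamma$, so Step 2 applies. It gives $\gamma=k_0+1$. Hence $b$ is positive and locally constant on $M^\circ$.

\emph{Step 4: $b$ is constant if $g$ is analytic.} Let $M'$ be the set where $\lambda$ is a simple eigenvalue. It is obtained from $M$ by removing $\{\lambda=0\}$, and also $\{\lambda=1\}$ if $k_1\geq1$.

We claim that $M'$ is connected. The nowhere dense set $\{\lambda=0\}$ is the zero set of the Killing tensor $I_{k_0-1}$. Suppose it separated a convex ball. Every geodesic joining the two sides would meet it. So the quadratic form of $I_{k_0-1}$ would vanish on an open set of vectors at a point where $I_{k_0-1}\neq0$, which is impossible. The same argument applies to $\{\lambda=1\}$ when $k_1\geq1$, and the claim follows.

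By (F3), the unit 1-form $dt=\sqrt\chi\,ds$ is closed and is defined up to sign on $M'$. So $t$ is a submersion from the universal cover of $M'$ onto an open interval $J$. Locally $\sqrt\lambda$ is an analytic function of $t$. Analytic continuation along the real line is single-valued, so $\sqrt\lambda=f(t)$ on the whole cover, for one analytic function $f>0$ on $J$.

Take $\varphi\in G$ with $\alpha_0\neq\alpha_1$. Lift the three paths $\varphi^j\circ\Gamma|_{(0,1]}$, $j=0,1,2$, to the cover. Along each of them $t$ tends to a finite limit and $f$ tends to $0$. So this limit is an endpoint of $J$, and two of the paths have the same endpoint.

By Step 2, near their ends these two paths carry the same function $b(\mu)$. One path is the image of the other under $\varphi$ or $\varphi^2$. So \eqref{semi} gives positive constants $a\neq1$ and $\beta$ with
$$b(a\mu)=\beta\,b(\mu)\quad\text{for small }\mu>0 .$$
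Letting $\mu\to0$ gives $\beta=1$. Iterating the contraction by $a$ or $a^{-1}$ then shows that $b(\mu)$ is a positive constant. By analyticity, $b$ is constant on $M^\circ$.

\emph{Step 5: the metric is of cone type.} In both cases $\lambda'^2=4b\lambda(1-\lambda)$ on $M^\circ$, with $b>0$ locally constant. Hence $\lambda''=2b(1-2\lambda)$.

By \eqref{warp}, the tensor $\nabla\Lambda=\frac12\nabla\operatorname{grad}\lambda$ acts on the eigenspaces of $L$ for $\lambda$, $0$ and $1$ as multiplication by
$$\frac{\lambda''}2=b(1-2\lambda),\qquad \frac{\lambda'^2}{4\lambda}=b(1-\lambda),\qquad -\frac{\lambda'^2}{4(1-\lambda)}=-b\lambda,$$
respectively. Therefore, on $M^\circ$,
$$\nabla\Lambda=b\,\big((1-\lambda)\Id-L\big).$$
The tensor in parentheses is smooth on $M$. It vanishes nowhere, because $1-\lambda$ and $1-2\lambda$ are both among its eigenvalues. So $b$ extends smoothly to $M$. It is locally constant on a dense open set, hence constant.

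Thus $L$ satisfies \eqref{ext} with $B=b$ and $m=b(1-\lambda)$. The identity satisfies \eqref{ext} with $m=B$. These two tensors span the space of BM-structures, so $g$ is of cone type.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $G$ be the full projective group in the first case, and the given connected group in the second. If $D(M,g)=1$, then $G$ acts by homotheties. If $D(M,g)\geq3$, then $g$ is of cone type by (F4), and Proposition \ref{prop:cone} applies. If $D(M,g)=2$, we apply Proposition \ref{prop:two} and then, if needed, Proposition \ref{prop:cone}. The set $F$ depends only on $[\nabla]$. So in all cases $G$ preserves a connection in $[\nabla]$ on $M\setminus F$, which proves the second part.

If $g$ is analytic and does not have constant curvature, then $W\not\equiv0$ and $F$ is empty. So $G$ is not essential, which proves the first part.
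\end{proof}

\begin{remark}\label{rmk:global}
Let $n\geq3$, and use polar coordinates $(t,\vartheta)$ on $S^n$. Let $h$ be a metric of non-constant curvature on $S^{n-1}$ that is round outside a small closed ball $K$. Remove from $S^n$ the pole $t=\pi$ and the set $\{t=\pi/2,\ \vartheta\in K\}$. Take the round metric for $t\leq\pi/2$, and $dt^2+\sin^2t\,h$ for $t\geq\pi/2$. This is a smooth metric of non-constant curvature on a connected manifold.

Its cone is locally a product with a line, and rescaling that line induces the complete projective field $\sin t\cos t\,\partial_t$. Consider a meridian from the pole $t=0$ to a point of the equator outside $K$. The flow preserves this geodesic segment, fixes its ends and moves its interior. An affine map of a segment that fixes both ends is the identity, so the flow is essential.

We do not know whether the second part of Theorem \ref{thm:global} holds for disconnected groups. Nor do we know whether an essential group always forces $F$ to have interior points.
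\end{remark}

\end{document}
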